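\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Number of subgroups of given index]{On the number of subgroups of given index in finite and arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of a prime $p$ and let $d\ge 3$ be prime to $p$. We show that $\SL_d(\F_q[t])$ has $n^{(1/8+o(1))\log_p n}$ subgroups of index at most $n$. The same formula, with the same constant, counts the congruence subgroups of an arithmetic group of any simply connected type in characteristic $p$, precisely when $p$ does not divide the determinant of the Cartan matrix (a tameness hypothesis is needed when $p\le 3$). It also holds for the corresponding compact groups over local fields, and for the Nottingham group when $p$ is odd. Hence the constant $1/8$ in Shalev's gap theorem for pro-$p$ groups is optimal for every prime, which answers a question of Mann.
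\end{abstract}
\maketitle

\section{Introduction}
For a group $G$ and a positive integer $n$, write $$s_n(G)$$ for the number of subgroups of $G$ of index at most $n$; when $G$ is profinite, only open subgroups are counted. Fusari and Spiga~\cite{FS}, sharpening a result of Borovik, Pyber and Shalev~\cite{BPS}, proved that a finite group of order $r$ has fewer than $7.372\cdot r^{\log_2(r)/4}$ subgroups. Palcoux and Spiga~\cite{PS} have extended this to intervals in the subgroup lattice. As functions of $r$ alone, these bounds are optimal. In the theory of subgroup growth, however, one counts subgroups of prescribed index in the finite quotients of a fixed group. There, exponents proportional to a logarithm appear again, and the right constant is harder to find. In this paper we find it in two well-known problems.

The first problem concerns pro-$p$ groups. Shalev~\cite{Sh} proved the following gap theorem: if $G$ is a pro-$p$ group and $s_n(G)\le n^{c\log_p n}$ for some $c<1/8$ and all large $n$, then $G$ is $p$-adic analytic, and so $s_n(G)$ grows polynomially. Mann~\cite{Ma} asked for the supremum of the constants $c$ with this property. For odd $p$, Barnea and Guralnick~\cite{BG} showed that it is at most $1/2$, by considering the first congruence subgroup of $\SL_2(\F_p[[t]])$.

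Throughout, $\GG$ denotes a simply connected, absolutely almost simple algebraic group, and $z(\GG)$ is the determinant of its Cartan matrix. Thus $z(\GG)$ equals $\ell+1$ in type $A_\ell$, equals $2$ in types $B_\ell$, $C_\ell$, $E_7$, equals $4$ in type $D_\ell$, equals $3$ in type $E_6$, and equals $1$ otherwise. A group over a local field is \emph{tame} if it splits over a tamely ramified extension. This is automatic for groups of inner type, and for all groups in characteristic $p\ge5$.

\begin{theorem}\label{thrm:local}
Let $K$ be one of the following:
\begin{enumerate}
\item a compact open subgroup of $\GG(F)$, where $F$ is a local field of characteristic $p$, $\GG$ is tame and $p\nmid z(\GG)$;
\item the Nottingham group over a finite field of odd characteristic $p$.
\end{enumerate}
Then $s_n(K)=n^{\left(\frac18+o(1)\right)\log_p n}$.
\end{theorem}

This applies to the first congruence subgroup of $\SL_2(\F_p[[t]])$ when $p$ is odd, and to that of $\SL_3(\F_2[[t]])$. These pro-$p$ groups are not $p$-adic analytic. Therefore \emph{the answer to Mann's question is $1/8$, for every prime $p$}.

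The second problem concerns the number $c_n(\Gamma)$ of congruence subgroups of index at most $n$ in an arithmetic group $\Gamma$. Its study was begun by Lubotzky~\cite{Lu}. In characteristic zero, $\log c_n(\Gamma)$ has order $(\log n)^2/\log\log n$. The constant was found by Goldfeld, Lubotzky and Pyber~\cite{GLP} and by Lubotzky and Nikolov~\cite{LN}, in some cases under the generalised Riemann hypothesis, and it depends on the root system. In positive characteristic, Ab\'ert, Nikolov and Szegedy~\cite{ANS} showed that $\log c_n(\Gamma)$ has order $(\log n)^2$ for Chevalley groups, with a few exceptions in characteristic $2$; see Salehi Golsefidy~\cite{SG} for other forms. As far as we know, the constant has not been found for any of these groups. It turns out to be independent of the group.

\begin{theorem}\label{thrm:global}
Let $\GG$ be defined over a global field $k$ of characteristic $p$, let $S$ be a finite non-empty set of places of $k$, and let $\Gamma$ be an infinite $S$-arithmetic subgroup of $\GG(k)$.
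\begin{enumerate}
\item\label{global1} If $p\nmid z(\GG)$ and $\GG$ is tame over $k_v$ for every $v\notin S$, then $c_n(\Gamma)=n^{\left(\frac18+o(1)\right)\log_p n}$.
\item\label{global2} If $p\mid z(\GG)$, then $c_n(\Gamma)\ge n^{(\gamma-o(1))\log_p n}$, where $D=\dim\GG$ and $\gamma=\frac{D^2}{(2D-1)(4D-1)}>\frac18$.
\end{enumerate}
When the congruence kernel of $\Gamma$ is finite, the same statements hold for $s_n(\Gamma)$.
\end{theorem}

For instance, the congruence kernel of $\SL_d(\F_q[t])$ is trivial for $d\ge3$ by~\cite{BMS}, and this gives the formula in the abstract. We do not determine the constant in case~\eqref{global2}, nor for wildly ramified forms.

Both theorems rest on a result about arbitrary finite groups. We say that subgroups $A$ and $B$ are \emph{$c$-close} if $|A:A\cap B|\le c$ and $|B:A\cap B|\le c$.

\begin{theorem}\label{thrm:finite}
For every $\varepsilon>0$ there is an integer $c$ with the following property. Every finite group $R$ has a family $\mathcal C$ of at most $|R|^{\varepsilon\log_2|R|+c}$ subgroups, such that each subgroup of $R$ is $c$-close to a subgroup $Z$ with $X'\le Z\le X$ for some $X\in\mathcal C$.
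\end{theorem}

What matters for us is that passing to $Z$ changes the index only by a bounded factor. The upper bounds then reduce to the inequality $|X/X'|_p\le C|K:X|$ for open subgroups $X$ of $K=\GG(\F_q[[t]])$, with $C$ independent of $q$. We derive this inequality from the semistability of the Lie bracket.

Several ideas have antecedents. Setting aside a few generators so that the rest of a group becomes tractable goes back to Sims~\cite{Si}, and it is used by Roney-Dougal and Tracey~\cite{RT} to count the subgroups of $\mathrm{Sym}(n)$. A reduction to abelian groups is also central in~\cite{GLP}. Graded Lie algebras were applied to these problems in~\cite{LSh,BG,ANS}. Those papers bound generator numbers and then count chains of subgroups, a method which cannot give a constant below $1/2$. The link between semistability of a tensor and the subspaces on which it vanishes appears in~\cite{BCC}.

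\section{Preliminaries}\label{sec:prelim}
Logarithms are to the base $2$ unless another base is shown. In a profinite group, $[X,Y]$ and $X'=[X,X]$ denote closed subgroups. The $p$-part of the order of a finite group $A$ is $|A|_p$. The prime $p$ is fixed, and we set
$$\sigma^-(G):=\liminf_{n\to\infty}\frac{\log_p s_n(G)}{(\log_p n)^2},\qquad \sigma^+(G):=\limsup_{n\to\infty}\frac{\log_p s_n(G)}{(\log_p n)^2}.$$
A group of order $p^a$ has at most $4p^{j(a-j)}$ subgroups of index $p^j$, see~\cite[Section~4]{Sh}. If it is elementary abelian, then it has at least $p^{j(a-j)}$ of them.

\subsection{Close subgroups}
Any three subgroups $A,B,C$ of a finite group satisfy
\begin{equation}\label{eq:triangle}
|A:A\cap C|\le |A:A\cap B|\,|B:B\cap C|.
\end{equation}

\begin{lemma}\label{lemma:close}
In a group of order $r$, at most $r^{\log(c!)+\log c}$ subgroups are $c$-close to a given subgroup $A$.
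\end{lemma}
\begin{proof}
Let $B$ be $c$-close to $A$. Then $A\cap B$ is the stabiliser of the point $1$ under a homomorphism $A\to\mathrm{Sym}(c)$. Since $A$ is generated by at most $\log r$ elements, there are at most $(c!)^{\log r}$ such homomorphisms. Moreover, $B$ is generated by $A\cap B$ and at most $\log c$ further elements.
\end{proof}

We quote two results. The first is due to Schlichting~\cite{Sc} and to Bergman and Lenstra~\cite{BL}.

\begin{lemma}\label{lemma:BL}
For every $m$ there is $c$ such that, if $Y\le H$ and $|Y:Y\cap Y^h|\le m$ for all $h\in H$, then $Y$ is $c$-close to a normal subgroup of $H$.
\end{lemma}

The second is due to Detomi and Shumyatsky~\cite{DS}.

\begin{lemma}\label{lemma:DS}
For every $\eta>0$ there is $c$ with the following property. Let $A$ be a subgroup of a finite group $C$, and suppose that a random element of $A$ commutes with a random element of $C$ with probability at least $\eta$. Then there are $T\unlhd C$ and $B\le A$ such that $|C:T|$, $|A:B|$ and $|[T,B]|$ are at most $c$.
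\end{lemma}

When $A=C$, the subgroup $T\cap B$ has index at most $c^2$ and derived subgroup of order at most $c$. This case is a theorem of P.~M.~Neumann~\cite{Ne}.

\subsection{The numbers $\sigma^\pm(G)$}

\begin{lemma}\label{lemma:comm}
If $G_0$ is an open subgroup of a profinite group $G$, then $\sigma^\pm(G_0)=\sigma^\pm(G)$.
\end{lemma}
\begin{proof}
Let $c=|G:G_0|$. Clearly $s_n(G_0)\le s_{cn}(G)$. If $|G:H|\le n$, then $H_0=H\cap G_0$ has index at most $n$ in $G_0$. The group $H$ is generated by $H_0$ and at most $\log c$ cosets of $H_0$, and $H_0$ has at most $cn$ cosets in $G$. Thus $s_n(G)\le (cn)^{\log c}s_n(G_0)$.
\end{proof}

The next computation is the one behind the constant $1/8$ in~\cite{Sh}.

\begin{lemma}\label{lemma:lower}
Let $\alpha,\kappa>0$. Suppose that, for all large integers $i$, the group $G$ has an open subgroup of index at most $p^{\alpha i+O(1)}$ with an elementary abelian quotient of order at least $p^{\kappa\alpha i-O(1)}$. Then $\sigma^-(G)\ge \kappa^2/(4+4\kappa)$.
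\end{lemma}
\begin{proof}
Put $u=\log_p n$ and $j=\lfloor\kappa u/(2+2\kappa)\rfloor$. There is an open subgroup of index at most $p^{u-j}$ with an elementary abelian quotient of rank at least $\kappa(u-j)-O(1)$. Counting subgroups of index $p^j$ in this quotient, we get
$$\log_p s_n(G)\ge j(\kappa u-(1+\kappa)j)-O(u)=\frac{\kappa^2u^2}{4+4\kappa}-O(u).\qedhere$$
\end{proof}

\section{Finite groups}\label{sec:finite}
In this section we prove Theorem~\ref{thrm:finite} and deduce a criterion for $\sigma^+(G)\le 1/8$. The word \emph{bounded} means bounded above in terms of $\varepsilon$ only.

\begin{proposition}\label{prop:few}
Let $\varepsilon>0$. There is $c$ such that every finite group $H$ has subgroups $Y$ and $N\unlhd A$ with the following properties: $Y$ is generated by at most $\varepsilon\log|H|+c$ elements, $N$ is $c$-close to $Y$, $A/N$ is abelian, and $|H:A|\le c$.
\end{proposition}
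\begin{proof}
Set
$$L=\lceil 2/\varepsilon\rceil,\qquad m=2^{4L},\qquad \eta=m^{-2},\qquad M=2^{8L/\eta^2}.$$
Let $x_1,x_2,\ldots$ be independent uniformly distributed elements of $H$. Let $Y_j=\langle x_1,\ldots,x_j\rangle$, and let $\delta_j$ be the expectation of $\log|Y_j:Y_{j-1}|$. As $\sum_j\delta_j\le\log|H|$, there is an integer $j$ with
$$m+1\le j\le m+1+\varepsilon\log|H|\qquad\text{and}\qquad\delta_j+\delta_{j+1}\le L.$$

Write $y=x_{j+1}$. By Markov's inequality, $|Y_{j+1}:Y_j|\le m$ with probability at least $3/4$. When this happens, two of $x_1,\ldots,x_{m+1}$ lie in the same right coset of $yY_jy^{-1}$, so $(x_ax_b^{-1})^y\in Y_j$ for some $a<b\le m+1$. Since $Y_j$ depends symmetrically on $x_1,\ldots,x_j$, the event $(x_jx_1^{-1})^y\in Y_j$ has probability at least $\frac34\binom{m+1}{2}^{-1}\ge\eta$. Put $x=x_jx_1^{-1}$. Then $x_1,\ldots,x_{j-1},x,y$ are independent and uniform, and $Y_j=\langle Y_{j-1},x\rangle$.

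For a fixed subgroup $Y$ and random $x,y\in H$, let $\pi(Y)$ be the probability that $x^y\in\langle Y,x\rangle$, and let $\delta(Y)$ be the expectation of $\log|\langle Y,x\rangle:Y|$. By the above, $\pi(Y_{j-1})-\frac{\eta}{2L}\delta(Y_{j-1})$ has expectation at least $\eta/2$. Hence some subgroup $Y$, generated by $j-1$ elements, satisfies
$$\pi(Y)\ge\eta/2\qquad\text{and}\qquad\delta(Y)\le 2L/\eta.$$
Let $\Sigma=\{x\in H\mid |\langle Y,x\rangle:Y|\le M\}$. By Markov's inequality, $|\Sigma|\ge(1-\eta/4)|H|$. In particular, every element of $H$ is a product of two elements of $\Sigma$. We have $|Y:Y\cap Y^x|\le M$ for $x\in\Sigma$, and so~\eqref{eq:triangle} gives $|Y:Y\cap Y^h|\le M^2$ for all $h\in H$. By Lemma~\ref{lemma:BL}, $Y$ is $c_1$-close to some $N_0\unlhd H$, with $c_1$ bounded.

Let $b(x)$ be the size of the conjugacy class of $xN_0$ in $H/N_0$. For $x\in\Sigma$, the group $\langle Y,x\rangle$ meets at most $Mc_1$ cosets of $N_0$. Thus $x^y\in\langle Y,x\rangle$ for a proportion at most $Mc_1/b(x)$ of the elements $y$. It follows that
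$$\frac{\eta}{2}\le\pi(Y)\le\frac\eta4+\frac{Mc_1}{|H|}\sum_{x\in H}\frac1{b(x)}.$$
So two random elements of $H/N_0$ commute with probability at least $\eta/(4Mc_1)$. By Neumann's theorem, $H/N_0$ has a subgroup $A/N_0$ of bounded index whose derived subgroup $N/N_0$ has bounded order. By~\eqref{eq:triangle}, the subgroups $Y$, $N$ and $A$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thrm:finite}$]
Let $r=|R|$ and $H\le R$. We construct $X$ and $Z$, and we count the possibilities for $X$ as $H$ varies.

Take $Y$, $N$ and $A$ as in Proposition~\ref{prop:few}. There are at most $r^{\varepsilon\log r+O(1)}$ possibilities for $Y$. By Lemma~\ref{lemma:close}, the same is true for $N$. We now work in ${\bf N}_R(N)/N$, which contains the abelian group $\bar A=A/N$.

Start from $C_0={\bf N}_R(N)/N$. As long as some $a\in\bar A$ satisfies $|C_i:{\bf C}_{C_i}(a)|>2^{1/\varepsilon}$, put $C_{i+1}={\bf C}_{C_i}(a)$. This process stops after at most $\varepsilon\log r$ steps, at a group $C$. Being the centraliser of at most $\varepsilon\log r$ elements, $C$ has at most $r^{\varepsilon\log r}$ possibilities once $N$ is given. Moreover, $C$ contains $\bar A$, and each element of $\bar A$ has at most $2^{1/\varepsilon}$ conjugates in $C$.

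By Lemma~\ref{lemma:DS}, there are subgroups $T\le C$ and $B\le\bar A$ of bounded index such that $[T,B]$ has bounded order. Replacing $B$ by $B\cap T$, we may suppose that $B\le T$. Then $W=[T,B]$ is normal in $T$. Define $X$ and $Z$ by letting $X/N$ be the preimage in $T$ of the centre of $T/W$, and $Z/N=BW$. Then $X'\le Z\le X$. The preimage of $B$ has bounded index both in $H$ and in $Z$, so $H$ and $Z$ are $c$-close with $c$ bounded.

The group $X$ is determined by $N$, $T$ and $W$. Given $N$ and $C$, Lemma~\ref{lemma:close} leaves $r^{O(1)}$ possibilities for $T$ and $W$. Altogether there are at most $r^{2\varepsilon\log r+O(1)}$ possibilities for $X$, and we finish by replacing $\varepsilon$ with $\varepsilon/2$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $G$ be a profinite group. Suppose that, for each $n\ge2$, there is a family $\mathcal N_n$ of at most $n^{O(1)}$ open normal subgroups, each of index at most $n^{O(1)}$, such that:
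\begin{enumerate}
\item\label{crit1} every open subgroup of index at most $n$ contains a member of $\mathcal N_n$;
\item\label{crit2} uniformly for $N\in\mathcal N_n$ and $X\le R=G/N$, we have $|X/X'|_p\le n^{o(1)}|R:X|$, and the $p'$-part of $X/X'$ is generated by $o(\log n)$ elements.
\end{enumerate}
Then $\sigma^+(G)\le1/8$.
\end{proposition}
\begin{proof}
Put $u=\log_p n$. By~\eqref{crit1}, it suffices to show that $\log_p s_n(R)\le u^2/8+o(u^2)$ uniformly for the groups $R$ in~\eqref{crit2}. Fix $\varepsilon>0$ and take $c$ and $\mathcal C$ from Theorem~\ref{thrm:finite}.

Fix $X\in\mathcal C$. We count the subgroups $Z$ with $X'\le Z\le X$ and $|R:Z|\le cn$. The $p'$-part of $Z/X'$ is generated by $o(u)$ elements, so it has $p^{o(u^2)}$ possibilities. Let $|X/X'|_p=p^a$ and $|X/Z|_p=p^j$. Then $p^j|R:X|\le cn$, and~\eqref{crit2} gives $a+j\le u+o(u)$. Therefore
$$j(a-j)\le j(u-2j)+o(u^2)\le u^2/8+o(u^2).$$
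Summing over $j$, we find at most $p^{u^2/8+o(u^2)}$ possibilities for $Z$.

Every subgroup of index at most $n$ in $R$ is $c$-close to such a $Z$, for some $X\in\mathcal C$. By Lemma~\ref{lemma:close},
$$\log_p s_n(R)\le u^2/8+O(\varepsilon u^2)+o(u^2),$$
where the constant in the $O$-term does not depend on $\varepsilon$. As $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\section{Notation and linear reductions}\label{sec:linear}
\subsection{Notation}
We let $q$ be a power of $p$, $\OO=\F_q[[t]]$, and $\Fb$ an algebraic closure of $\F_p$. Let $M$ be a free $\Fb[[t]]$-module of finite rank. A \emph{lattice} is a submodule $aM$ of $M[1/t]$ with $a\in\GL(M[1/t])$, and $\nu(aM)$ denotes the $t$-adic valuation of $\det a$. For a lattice contained in $M$, this is its codimension over $\Fb$.

Until the end of Section~\ref{sec:coprime}, and in the Appendix, we assume that $p\nmid z(\GG)$. We let $\g$ be the Lie algebra of $\GG$, and $D=\dim\g$.

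Over $\Fb$, the $\GG$-module $\g$ is irreducible, unless $\GG$ has type $G_2$ and $p=3$, or type $F_4$ and $p=2$. In these two cases $\g$ has a unique non-zero proper submodule, which contains the short root spaces and no long root space~\cite{Hi}. In both cases there are two short roots with short sum, and two long roots with long sum, and the corresponding structure constants are non-zero modulo $p$. Thus we always have the following property.
\begin{equation}\label{eq:uniserial}
\begin{gathered}
\text{The $\GG$-submodules of $\g$ form a chain, and}\\
\text{$[\mathfrak a,\mathfrak a]\not\subseteq\mathfrak b$ for each composition factor $\mathfrak a/\mathfrak b$.}
\end{gathered}
\end{equation}
In particular, $\g$ is perfect and has trivial centre.

\subsection{Linear reductions}
We need three facts. The first one is an inequality for lattices.

\begin{proposition}\label{prop:lattices}
Let $\GG$ be defined over $\Fb$ and let $M=\g[[t]]$. If $U,V,W$ are lattices with $[U,V]\subseteq W$, then $\nu(W)\le\nu(U)+\nu(V)$.
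\end{proposition}

The second one attaches a linear space to a finite subgroup.

\begin{lemma}\label{lemma:tangent}
Let $\GG$ be defined over $\F_q$ and let $H\le\GG(\F_q)$. Let $\mathcal A\subseteq\mathrm{End}(\g)$ be the $\F_q$-span of $\{\Ad(h)-1\mid h\in H\}$, and let $\mathfrak h=\{x\in\g\mid\ad(x)\in\mathcal A\}$. Then $|H|\le C_0|\mathfrak h|$, where $C_0$ depends only on $p$ and on the root system.
\end{lemma}

Proposition~\ref{prop:lattices} is proved in Section~\ref{sec:lattices} and Lemma~\ref{lemma:tangent} in Section~\ref{sec:tangent}. The third fact replaces additive subgroups by lattices, at no cost.

\begin{lemma}\label{lemma:borel}
Let $\Lambda$ be a free $\OO$-module of finite rank and let $U,W$ be open additive subgroups of $\Lambda$. Let $\mathcal E$ be a set of $\OO$-linear endomorphisms of $\Lambda$ mapping $U$ into $W$. Then, for some embedding $\F_q\to\Fb$, there are lattices $U^*,W^*$ contained in $\Lambda\otimes_\OO\Fb[[t]]$ such that each element of $\mathcal E$ maps $U^*$ into $W^*$ and
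$$\frac{|\Lambda:W|}{|\Lambda:U|}\le q^{\nu(W^*)-\nu(U^*)}.$$
\end{lemma}
\begin{proof}
Choose $m$ with $t^m\Lambda\subseteq U\cap W$. The space $(\Lambda/t^m\Lambda)\otimes_{\F_p}\Fb$ is a module over $\mathcal B=(\OO/t^m\OO)\otimes_{\F_p}\Fb$. Consider the pairs $(U_1,W_1)$ of $\Fb$-subspaces, of codimensions $\log_p|\Lambda:U|$ and $\log_p|\Lambda:W|$, such that $\mathcal E$ maps $U_1$ into $W_1$. They form a non-empty closed subset of a product of two Grassmannians.

The elements of $\mathcal E$ are $\mathcal B$-linear, so the connected commutative group $\mathcal B^\times$ acts on this set. By Borel's fixed point theorem, it fixes a pair $(U_1,W_1)$. Since $\mathcal B^\times$ spans $\mathcal B$, both $U_1$ and $W_1$ are $\mathcal B$-submodules.

Now $\mathcal B$ is a product of $\log_p q$ copies of $\Fb[t]/(t^m)$, one for each embedding $\F_q\to\Fb$, and $U_1,W_1$ decompose accordingly. In some component, the codimension of $W_1$ minus the codimension of $U_1$ is at least the average value, which is $\log_q(|\Lambda:W|/|\Lambda:U|)$. Let $U^*$ and $W^*$ be the preimages of these components.
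\end{proof}

\section{The local case}\label{sec:local}
In this section we prove Theorem~\ref{thrm:local}.

Let $K$ be a pro-$p$ group and let $K=K(a)\ge K(a+1)\ge\cdots$, with $a\ge1$, be open normal subgroups having trivial intersection and satisfying $[K(i),K(j)]\le K(i+j)$. Put $L_i=K(i)/K(i+1)$. Commutators make $\Lambda=\prod_{i\ge a}L_i$ into a Lie ring. For a closed subgroup $X$, let $X_i$ be the image of $X\cap K(i)$ in $L_i$, and let $\gr X=\prod_iX_i$. We have $|\Lambda:\gr X|=|K:X|$ and $[\gr X,\gr Y]\subseteq\gr[X,Y]$. If $X_i=L_i$ for all $i\ge m$, then $X\ge K(m)$.

We call $K$ \emph{admissible} if the chain can be chosen so that the following hold.
\begin{enumerate}
\item[(A1)] For some constants $\alpha>0$ and $b$, we have $\log_p|K:K(i)|=\alpha i+O(1)$, and $K(i)/K(2i-b)$ is elementary abelian for all large $i$.
\item[(A2)] For some $\mu$, we have $L_l=\sum_{i\in I}[L_i,L_{l-i}]$ whenever $I$ consists of $\mu$ consecutive integers between $a$ and $l-a$.
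\item[(A3)] For some $C$, we have $|\Lambda:W|\le C|\Lambda:U|^2$ whenever $U,W$ are open graded additive subgroups with $[U,U]\subseteq W$.
\end{enumerate}

\begin{lemma}\label{lemma:admissible}
Let $K$ be admissible and let $X,Y$ be open subgroups. Then
\begin{enumerate}
\item\label{adm1} $[X,Y]\ge K(m)$ for some $m\le 2a+\mu(1+\log(|K:X||K:Y|))$,
\item\label{adm2} $|X/X'|\le C|K:X|$,
\item\label{adm3} $\sigma^-(K)=\sigma^+(K)=1/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be the number of $i$ with $X_i\ne L_i$ plus the number of $i$ with $Y_i\ne L_i$. Then $f\le\log(|K:X||K:Y|)$. If $l\ge 2a+\mu(f+1)$, there are $f+1$ disjoint sets $I$ as in (A2). On one of them we have $X_i=L_i$ and $Y_{l-i}=L_{l-i}$ throughout. Hence $[X,Y]_l=L_l$, and~\eqref{adm1} follows.

In particular $X'$ is open, and (A3) applied to $U=\gr X$ and $W=\gr X'$ gives~\eqref{adm2}.

By~\eqref{adm1}, all open subgroups of index at most $n$ contain a common $K(m)$ with $m=O(\log n)$. So Proposition~\ref{prop:criterion} applies with $\mathcal N_n=\{K(m)\}$, and $\sigma^+(K)\le1/8$. Finally, (A1) and Lemma~\ref{lemma:lower} with $\kappa=1$ give $\sigma^-(K)\ge1/8$.
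\end{proof}

\begin{lemma}\label{lemma:tame}
If $\GG$ is a tame group over $F=\F_q((t))$, then $\GG(F)$ has an admissible open subgroup.
\end{lemma}
\begin{proof}
Let $E/F$ be a finite tamely ramified Galois extension splitting $\GG$, with Galois group $\Theta$ and valuation $v$. The finite group $\Theta$ fixes the barycentre of a facet of the Bruhat--Tits building of $\GG(E)$. Hence it preserves the Moy--Prasad filtration of $\g(E)$ at this point~\cite{MP}. In a suitable Chevalley basis, this filtration is defined by the function
$$\omega\Big(\sum_i c_ih_i+\sum_\beta c_\beta e_\beta\Big)=\min_{i,\beta}\{v(c_i),\,v(c_\beta)+\xi(\beta)\},$$
where $\xi$ is a homomorphism from the root lattice to $\mathbb Q$. We have $\omega([x,y])\ge\omega(x)+\omega(y)$. Rescale $v$ and $\xi$ so that both take integer values, and put $\mu=v(t)$.

The graded ring of $E$ is $\gr E=\F_{q'}[s,s^{-1}]$, where $\F_{q'}$ is the residue field. In it, $t$ becomes a scalar multiple of $s^e$, where $e$ is the ramification index. The graded Lie algebra of $\g(E)$ is $\g_0\otimes\gr E$, where $\g_0$ is the split form of $\g$ over $\F_p$. It contains the graded Lie algebra $L=\bigoplus_{i\in\mathbb Z}L_i$ of $\g(F)$, which is free of rank $D$ over $\F_q[t,t^{-1}]$.

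We claim that a basis of $L$ is a basis of $\g_0\otimes\F_{q'}(s)$. By tameness, $E$ contains an integral element $\theta$ of trace $1$. If the initial form of $y\in\g(E)$ is fixed by $\Theta$, then $\sum_{\tau\in\Theta}\tau(\theta y)$ lies in $\g(F)$ and has the same initial form. So $L$ is the set of all $\Theta$-fixed elements of $\g_0\otimes\gr E$. Again by tameness, $\Theta$ acts faithfully on the field $\F_{q'}(s)$. By Galois descent, the $\Theta$-fixed vectors span $\g_0\otimes\F_{q'}(s)$. Each of them has a non-zero multiple in $L$, and the claim follows.

Identify a neighbourhood of $1$ in $\GG(F)$ with a neighbourhood of $0$ in $\g(F)$, by an analytic chart whose differential is the identity. The expansions of the group law and of the commutator~\cite[Part~II, Chapters~IV and~V]{Se} give a constant $b$ with the following property. If $\omega(x)\ge i$ and $\omega(y)\ge j$ with $i,j$ large, then the product of $x$ and $y$ differs from $x+y$ by an element of $\omega$-value at least $i+j-b$. Moreover, their group commutator differs from their Lie bracket by an element of $\omega$-value at least $i+j+\min(i,j)-b$.

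Fix a large $a>b$. For $i\ge a$, put $K(i)=\{x\mid\omega(x)\ge i\}$, and let $K=K(a)$. These subgroups form a chain as above, with Lie ring $\Lambda=\prod_{i\ge a}L_i$. Multiplication in $K(i)/K(2i-b)$ is addition, and $|K(i):K(i+\mu)|=q^D$. This proves (A1).

Since $\g_0$ is perfect, the claim shows that $L/[L,L]$ is a graded torsion module over $\F_q[t,t^{-1}]$, and so it is zero. For fixed $l$, the subgroup $[L_i,L_{l-i}]$ depends only on $i$ modulo $\mu$. This proves (A2).

Let $U,W$ be as in (A3). The Lie algebra $\Lambda$ is a free $\OO$-module of rank $D$. Take $U^*,W^*$ from Lemma~\ref{lemma:borel}, with $\mathcal E=\ad(U)$, and let $V^*$ be the $\Fb[[t]]$-span of $U$. Then $[U^*,V^*]\subseteq W^*$ and $q^{\nu(V^*)}\le|\Lambda:U|$. Extend the embedding $\F_q\to\Fb$ to $\F_{q'}$. By the claim, $\Lambda\otimes_\OO\Fb[[s]]$ is a lattice in $\g_0\otimes\Fb((s))$; let $\nu_0$ be its $\nu$-value, which does not depend on the embedding. Applying Proposition~\ref{prop:lattices} to the $\Fb[[s]]$-spans of $U^*,V^*,W^*$, we obtain
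$$e\nu(W^*)+\nu_0\le (e\nu(U^*)+\nu_0)+(e\nu(V^*)+\nu_0).$$
Hence $|\Lambda:W|/|\Lambda:U|\le q^{\nu_0/e}|\Lambda:U|$, which is (A3).
\end{proof}

\begin{lemma}\label{lemma:nottingham}
If $p$ is odd, then the Nottingham group over $\F_q$ is admissible.
\end{lemma}
\begin{proof}
For $i\ge1$, let $K(i)$ consist of the substitutions $t\mapsto t+O(t^{i+1})$. Then $K(i)/K(2i)$ is elementary abelian and $L_i=\F_qe_i$, with $[xe_i,ye_j]=(i-j)xye_{i+j}$ up to a global sign; see~\cite{Ca}. So (A1) holds, and (A2) holds with $\mu=2$.

Observe that open additive subgroups $A,B$ of $\OO$ satisfy $|\OO:xB|\le|\OO:A||\OO:B|$, when $x\in A$ has minimal valuation. For $i\ge1$, identify $\Lambda_i=\prod_{j\ge0}L_{i+pj}$ with $\OO$ by sending $e_{i+pj}$ to $t^j$. The bracket $\Lambda_{i+1}\times\Lambda_i\to\Lambda_{2i+1}$ is then multiplication, up to sign. Hence, for $U,W$ as in (A3),
$$|\Lambda_{2i+1}:W\cap\Lambda_{2i+1}|\le|\Lambda_{i+1}:U\cap\Lambda_{i+1}|\,|\Lambda_i:U\cap\Lambda_i|.$$
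As $i$ runs through $1,\ldots,p$, each of $i$, $i+1$ and $2i+1$ runs through all residues modulo $p$. Multiplying these $p$ inequalities, we obtain (A3) with $C=|\Lambda:\bigoplus_{i=1}^p\Lambda_{2i+1}|$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thrm:local}$]
Any two compact open subgroups of $\GG(F)$ have a common open subgroup. Hence the theorem follows from Lemmas~\ref{lemma:comm}, \ref{lemma:admissible}, \ref{lemma:tame} and~\ref{lemma:nottingham}.
\end{proof}

\section{Uniform estimates}\label{sec:uniform}
A congruence subgroup of index $n$ may involve a place whose residue field has order a positive power of $n$. So, for Theorem~\ref{thrm:global}, we cannot allow the constant in Lemma~\ref{lemma:admissible}~\eqref{adm2} to grow like a power of $q$.

In this section $\GG$ is defined over $\F_q$, $K=\GG(\OO)$, and $K(m)$ is the kernel of reduction modulo $t^m$. Thus $K(0)=K$ and $K/K(1)=\GG(\F_q)$. For $i\ge1$ we have $K(i)/K(i+1)\cong\g$; conjugation induces the adjoint action, and commutators induce the Lie bracket. As $\g$ is perfect, $[K(m),K(m)]=K(2m)$ for $m\ge1$. Recall that $(q-1)^D\le|\GG(\F_q)|\le(q+1)^D$. All constants in this section depend only on $p$ and on the root system.

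\begin{proposition}\label{prop:abelianisation}
There is a constant $C$ such that $|X/X'|_p\le C|K:X|$ for every open subgroup $X$ of $K$.
\end{proposition}
\begin{proof}
Let $X_0$ be the image of $X$ in $\GG(\F_q)$. By the Borel--Tits theorem~\cite{BT}, $X_0$ lies in a parabolic $\F_q$-subgroup $\mathbf P$, possibly $\GG$ itself, whose unipotent radical contains ${\bf O}_p(X_0)$. Choose a cocharacter $\lambda$ over $\F_q$ such that $\mathbf P$ consists of the elements $g$ for which $\lim_{s\to0}\lambda(s)g\lambda(s)^{-1}$ exists. Reduction modulo $t$, followed by this limit, is a homomorphism $\pi:X\to\GG(\F_q)$. Let $Q$ be its kernel and $H$ its image. Then $H$ centralises $\lambda$ and $H\cong X_0/{\bf O}_p(X_0)$. We have
\begin{equation}\label{eq:split}
|X/X'|_p\le|H/H'|_p\cdot|Q:[Q,X]|.
\end{equation}

The kernel of $\Ad$ is central of order prime to $p$, so $\Ad(H)\le\GL_D(\F_q)$ has no non-trivial normal $p$-subgroup. By the theorem of Larsen and Pink~\cite[Theorem~0.2]{LP}, such a group has a normal subgroup, of index bounded in terms of $D$, which is an extension of an abelian $p'$-group by a product of non-abelian simple groups. Hence $|H/H'|_p$ is at most a constant.

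It remains to bound $|Q:[Q,X]|$. Embed $\GG$ in some $\SL_d$ over $\F_q$. Conjugation by $\lambda$ decomposes the matrix algebra $\mathrm M_d(\F_q)$, and its subspace $\g$, into weight spaces. Fix an integer $\mu$ greater than twice the absolute value of every weight. For $y$ of weight $w$, give $yt^j$ the degree $\mu j+w$. Degrees add under multiplication, and $\mu j+w$ determines both $j$ and $w$. Each $g\in X$ equals $\pi(g)$ plus terms of positive degree.

Let $1\ne g\in Q$, and let $yt^j$ be the homogeneous component of $g-1$ of least degree, say $i$. Then $y\in\g$, because
$$\lambda(s)\,g(s^\mu)\,\lambda(s)^{-1}=1+s^iy+O(s^{i+1})$$
is a point of $\GG(\F_q[[s]])$ and $i\ge1$. For an open subgroup $A\le Q$, let $A[i]$ consist of those $g\in A$ for which $g-1$ has no terms of degree less than $i$. Taking the component of degree $i$ embeds $A[i]/A[i+1]$ in the additive group of $\Lambda=\g[[t]]$. In this proof, $\gr A\subseteq\Lambda$ denotes the product of these images over all $i\ge1$. For open $B\le A$ we have $|\gr A:\gr B|=|A:B|$.

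Choose $m\ge1$ with $K(m)\le Q$. For each $j\ge m$ and each weight vector $y\in\g$, the group $K(m)$ has an element $1+yt^j+O(t^{j+1})$. By the choice of $\mu$, this gives $\gr K(m)=t^m\Lambda$. Also $[Q,X]\ge K(2m)$. So $U=\gr Q$ and $W=\gr[Q,X]$ are open in $\Lambda$, and
\begin{equation}\label{eq:indexU}
|\Lambda:U|=\frac{q^{Dm}}{|Q:K(m)|}=\frac{q^D}{|\GG(\F_q)|}\,|K:Q|\le 2^D|H|\,|K:X|.
\end{equation}
Computing the terms of least degree in commutators, we see that
$$[U,U]\subseteq W\qquad\text{and}\qquad(\Ad(h)-1)U\subseteq W\quad\text{for all }h\in H.$$

Take $U^*,W^*$ from Lemma~\ref{lemma:borel}, with $\mathcal E=\ad(U)\cup\{\Ad(h)-1\mid h\in H\}$. Let $\mathfrak h$ be the space attached to $H$ in Lemma~\ref{lemma:tangent}. Since $W^*$ is a vector space over $\Fb$, every $\F_q$-linear combination of elements of $\mathcal E$ maps $U^*$ into $W^*$. In particular $[\mathfrak h,U^*]\subseteq W^*$. Therefore the $\Fb[[t]]$-span $V^*$ of $U+\mathfrak h$ satisfies $[U^*,V^*]\subseteq W^*$.

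For $x\in\mathfrak h$, the map $\ad(x)$ commutes with the action of $\lambda$. As $\g$ has trivial centre, $x$ has weight zero. Thus $\mathfrak h$ lies in degree zero, and $U\cap\mathfrak h=0$. From Proposition~\ref{prop:lattices}, \eqref{eq:indexU} and Lemma~\ref{lemma:tangent}, we deduce
$$|Q:[Q,X]|=|U:W|\le q^{\nu(W^*)-\nu(U^*)}\le q^{\nu(V^*)}\le\frac{|\Lambda:U|}{|\mathfrak h|}\le 2^DC_0|K:X|.$$
The result now follows from~\eqref{eq:split}.
\end{proof}

\begin{proposition}\label{prop:level}
There is a constant $q_0$ such that, for $q\ge q_0$ and for all open subgroups $X,Y$ of $K$, we have $[X,Y]\ge K(m)$ for some $m\ge0$ with $q^m\le(|K:X||K:Y|)^6$.
\end{proposition}
\begin{proof}
For large $q$, the group $\GG(\F_q)$ is perfect and its non-trivial complex representations have degree at least $(q-1)/2$, see~\cite{LS}. So its proper subgroups have index at least $\sqrt q$. Also for large $q$, Lemma~\ref{lemma:tangent} with $H=\GG(\F_q)$ forces $\mathfrak h=\g$. Hence the subspaces $(\Ad(h)-1)\g$, with $h\in\GG(\F_q)$, generate $[\g,\g]=\g$. It follows that $K'=K$, and this settles the case $X=Y=K$.

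For $i\ge1$, let $X_i\subseteq\g$ be the image of $X\cap K(i)$ in $K(i)/K(i+1)$, and define $Y_i$ likewise. We claim that $X\ne K$ implies $|K:X|\ge\sqrt q$. This is clear unless $X$ maps onto $\GG(\F_q)$. In that case some $X_i$ is a proper invariant subgroup of $\g$. Then $\GG(\F_q)$ has a non-trivial orbit on $\g/X_i$, and so $|K:X|\ge|\g:X_i|\ge\sqrt q$. Thus we may suppose that $n=|K:X||K:Y|\ge\sqrt q$.

Suppose that $|\g:X_i|<\sqrt q$ and $|\g:Y_j|<\sqrt q$. Then $[X_i,Y_j]$ generates $\g$ additively. Otherwise it is killed by a non-zero additive map $\varphi:\g\to\F_p$. Choose $x,y\in\g$ with $\varphi([x,y])\ne0$. The pairing $(b,c)\mapsto\varphi(bc[x,y])$ on $\F_q\times\F_q$ is non-degenerate. However, it vanishes on $\{b\mid bx\in X_i\}\times\{c\mid cy\in Y_j\}$, where both factors have order greater than $\sqrt q$. This is a contradiction.

Among the groups $X_i$ and $Y_j$, at most $2\log_q n$ have index at least $\sqrt q$ in $\g$. Put $m=\lfloor2\log_q n\rfloor+2$. Every $l\ge m$ can be written as $i+j$ with $i,j$ as in the previous paragraph, so $[X,Y]$ covers $K(l)/K(l+1)$. Hence $[X,Y]\ge K(m)$, and $q^m\le n^2q^2\le n^6$.
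\end{proof}

\section{The global case}\label{sec:global}
In this section we prove Theorem~\ref{thrm:global}. Let $\bar\Gamma$ be the closure of $\Gamma$ in the restricted product of the groups $\GG(k_v)$, for $v\notin S$. Then $c_n(\Gamma)=s_n(\bar\Gamma)$. As $\Gamma$ is infinite, the strong approximation theorem~\cite{Pr} shows that $\bar\Gamma$ is a compact open subgroup. If the congruence kernel is finite, then $\bar\Gamma$ and the profinite completion of $\Gamma$ have isomorphic open subgroups. So the last assertion of the theorem follows from the others, by Lemma~\ref{lemma:comm}.

\subsection{The case $p\nmid z(\GG)$}\label{sec:coprime}
Let $q_v$ be the order of the residue field at $v$. For almost all $v$, the group $\GG$ extends to a semisimple group scheme over the valuation ring $\F_{q_v}[[t]]$. Such a scheme is the base change of its special fibre $\GG_v$, see~\cite[XXIV, 1.21]{SGA}.

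Hence there is a finite non-empty set $\Sigma$ of places outside $S$ such that, for $v\notin S\cup\Sigma$, the group $\GG(k_v)$ has the compact open subgroup $K_v=\GG_v(\F_{q_v}[[t]])$ and $q_v\ge q_0$. For $v\in\Sigma$, let $K_v$ be the admissible subgroup given by Lemma~\ref{lemma:tame}. By Lemma~\ref{lemma:comm}, we may replace $\bar\Gamma$ with $K=\prod_{v\notin S}K_v$. As $K$ has an admissible quotient, $\sigma^-(K)\ge1/8$. It remains to verify the hypotheses of Proposition~\ref{prop:criterion}.

Let $H$ be an open subgroup of index at most $n$. It contains the product of all but finitely many factors. Label the remaining factors, including those indexed by $\Sigma$, as $K_1,\ldots,K_f$. Let $X_i$ and $Y_i$ be the projections to $K_i$ of
$$H\cap(K_1\times\cdots\times K_i)\qquad\text{and}\qquad H\cap(K_i\times\cdots\times K_f),$$
respectively. Then
\begin{equation}\label{eq:product}
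\prod_{i=1}^f|K_i:X_i|=\prod_{i=1}^f|K_i:Y_i|=|K:H|.
\end{equation}
A commutator of elements of the two displayed groups lies in $K_i$. Therefore $[X_i,Y_i]\le H$. By Lemma~\ref{lemma:admissible}~\eqref{adm1}, Proposition~\ref{prop:level} and~\eqref{eq:product}, $H$ contains a subgroup $N=\prod_vK_v(m_v)$ with
\begin{equation}\label{eq:level}
\prod_{v\notin S\cup\Sigma}q_v^{m_v}\le n^{12}\qquad\text{and}\qquad m_v\le C_1\log n\quad\text{for }v\in\Sigma,
\end{equation}
where $C_1$ is a constant. Let $\mathcal N_n$ consist of all subgroups $N$ satisfying~\eqref{eq:level}. They have index $n^{O(1)}$. There are $n^{O(1)}$ of them, because $k$ has $O(x)$ effective divisors of norm at most $x$. This gives hypothesis~\eqref{crit1}.

Now fix $N\in\mathcal N_n$, and let $K_1,\ldots,K_f$ be the factors with $m_v>0$; these include the factors indexed by $\Sigma$. Only finitely many places have $q_v$ below a given bound, so~\eqref{eq:level} gives $f=o(\log n)$ uniformly in $N$. Let $X\le R=K/N$. Its preimage in $K_1\times\cdots\times K_f$ has a normal series with factors $X_i\le K_i$ as above, where $\prod_i|K_i:X_i|=|R:X|$. By Lemma~\ref{lemma:admissible}~\eqref{adm2} and Proposition~\ref{prop:abelianisation}, there is a constant $C$ with
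$$|X/X'|_p\le\prod_{i=1}^f|X_i/X_i'|_p\le C^f|R:X|=n^{o(1)}|R:X|.$$

Finally, let $\ell\ne p$ be a prime. A Sylow $\ell$-subgroup of $X$ embeds in a product of at most $f$ groups $\GG_v(\F_{q_v})$, and hence in $\GL_d(\Fb)^f$ with $d$ depending only on $\GG$. A finite $\ell$-subgroup of $\GL_d(\Fb)$ is monomial, so it is generated by at most $d+\log(d!)$ elements. Hence the $p'$-part of $X/X'$ is generated by $O(f)=o(\log n)$ elements. This gives hypothesis~\eqref{crit2} and proves part~\eqref{global1} of the theorem.

\subsection{The case $p\mid z(\GG)$}
By Chebotarev's theorem, $\GG$ splits over $k_v=\F_q((t))$ for some $v\notin S$. Let $K=\GG(\OO)$ be the Chevalley group over $\OO$, with congruence subgroups $K(m)$. By Lemma~\ref{lemma:comm}, $\sigma^-(\bar\Gamma)\ge\sigma^-(K)$.

The Cartan matrix is singular modulo $p$. So there is an integral combination $\chi$ of the simple coroots, with coefficients not all divisible by $p$, such that $p$ divides $\langle\beta,\chi\rangle$ for every root $\beta$. For $i\ge1$ put
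$$X_i=\chi(1+t^i\OO)K(2i).$$
For $u\in1+t\OO$, we have $\chi(u)\in K(2i)$ if and only if $u\in1+t^{2i}\OO$. Thus $|X_i:K(2i)|=q^i$ and $|K:X_i|=q^{(2D-1)i+O(1)}$.

The group $K(2i)/K(4i)\cong\g\otimes t^{2i}\OO/t^{4i}\OO$ is elementary abelian of order $q^{2Di}$. It is centralised by $\chi(1+t^i\OO)$, because $u^p\equiv1\pmod{t^{2i}}$ for $u\in1+t^i\OO$. So $X_i/K(4i)$ is abelian, and it therefore has an elementary abelian quotient of order $q^{2Di}$. Lemma~\ref{lemma:lower} with $\kappa=2D/(2D-1)$ gives
$$\sigma^-(K)\ge\frac{D^2}{(2D-1)(4D-1)}.$$
This proves part~\eqref{global2} and completes the proof of Theorem~\ref{thrm:global}.

\section{Appendix}
\subsection{Proof of Proposition~\ref{prop:lattices}}\label{sec:lattices}
The group $\mathbf S=\SL(\g)^3$ acts on the space of bilinear maps $\psi:\g\times\g\to\g$ by
$$((a,b,c)\psi)(x,y)=c\,\psi(a^{-1}x,b^{-1}y).$$
Let $\beta$ be the Lie bracket. We first show that $0$ is not in the closure of the orbit of $\beta$.

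Suppose that it is. By Kempf's theorem~\cite[Theorem~3.4 and Corollary~3.5]{Ke}, there is a cocharacter $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of $\mathbf S$ such that $\lim_{s\to0}\lambda(s)\beta=0$ and the parabolic subgroup defined by $\lambda$ contains the stabiliser of $\beta$. Let $F_i^w$ be the sum of the weight spaces of $\lambda_i$ of weight at least $w$. The condition on the limit says that
\begin{equation}\label{eq:unstable}
[F_1^w,F_2^{w'}]\subseteq F_3^{w+w'+1}\qquad\text{for all }w,w'.
\end{equation}
The stabiliser of $\beta$ contains the diagonal copy of $\Ad(\GG)$, so every $F_i^w$ is a $\GG$-submodule.

Let $\mathfrak a/\mathfrak b$ be a composition factor of $\g$, and let $w_i$ be the largest integer with $\mathfrak a\subseteq F_i^{w_i}$. By~\eqref{eq:uniserial}, we have $F_i^{w_i+1}\subseteq\mathfrak b$ and $[\mathfrak a,\mathfrak a]\not\subseteq\mathfrak b$. So~\eqref{eq:unstable} gives $w_1+w_2+1\le w_3$. Multiply this by $\dim(\mathfrak a/\mathfrak b)$ and sum over the composition factors. Since the weights of each $\lambda_i$ add up to zero, we obtain $D\le0$, which is absurd.

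Invariants of a reductive group separate disjoint closed invariant subsets~\cite{MFK}. Hence there is a homogeneous $\mathbf S$-invariant polynomial $P$ over $\Fb$, of degree $d>0$, with $P(\beta)\ne0$.

Write $U=aM$, $V=bM$ and $W=cM$, and put $\beta'(x,y)=c^{-1}[ax,by]$. Over an algebraic closure of $\Fb((t))$, each of $a,b,c$ is a scalar multiple of a map of determinant $1$. Therefore
$$P(\beta')^D=\left(\frac{\det a\cdot\det b}{\det c}\right)^dP(\beta)^D.$$
The hypothesis $[U,V]\subseteq W$ means that the coefficients of $\beta'$ lie in $\Fb[[t]]$. So the left hand side has non-negative valuation, while $P(\beta)$ is a non-zero constant. It follows that $\nu(U)+\nu(V)-\nu(W)\ge0$.\qed

\subsection{Proof of Lemma~\ref{lemma:tangent}}\label{sec:tangent}
The identity $(g-1)(h-1)=(gh-1)-(g-1)-(h-1)$ shows that $\mathcal A$ is closed under multiplication. Put $\bar{\mathcal A}=\mathcal A\otimes_{\F_q}\Fb$ and
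$$\mathbf H=\{g\in\GG(\Fb)\mid\Ad(g)\in1+\bar{\mathcal A}\}.$$
This is a closed submonoid of $\GG(\Fb)$, and hence a closed subgroup. It contains $H$. Differentiating, we see that $\ad$ maps the Lie algebra of $\mathbf H$ into $\bar{\mathcal A}$. Thus $\dim\mathbf H\le\dim_{\F_q}\mathfrak h$.

Use an $\F_q$-basis of $\g$ to regard $\Ad(\GG)$ as a closed subvariety of the affine space of $D\times D$ matrices. Its degree $\Delta$ depends only on $p$ and on the root system, because all forms of $\GG$ are isomorphic over $\Fb$. The variety $\Ad(\mathbf H)$ is the intersection of $\Ad(\GG)$ with an affine subspace. By B\'ezout's inequality, the degrees of its irreducible components add up to at most $\Delta$.

An irreducible affine variety over $\Fb$, of dimension $h$ and degree $\delta$, has at most $\delta q^h$ points with coordinates in $\F_q$. This follows by induction on $h$, by cutting with the $q$ hyperplanes on which a non-constant coordinate takes a value in $\F_q$. Hence
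$$|H|\le z(\GG)\,|\Ad(H)|\le z(\GG)\,\Delta\,q^{\dim\mathbf H}\le z(\GG)\,\Delta\,|\mathfrak h|,$$
and we may take $C_0=z(\GG)\Delta$.\qed

\end{document}
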